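\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Q{\mathbb{Q}}
\def\qP{\mathbf{P}}
\def\qE{\mathbf{E}}
\def\qV{\mathbf{Var}}
\def\qC{\mathbf{Cov}}
\def\V{\mathsf{V}}
\def\ex{\mathrm{ex}}
\def\tn{\mathfrak{t}_n}
\def\vp{\varepsilon}

\title{Gaussian fluctuations of first passage percolation\\ on random triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the order and the limit law of the fluctuations of first passage percolation with exponential lengths on the dual of a uniform triangulation with $n$ vertices. Given the triangulation, the passage time between two typical faces is asymptotically Gaussian, and its variance is equivalent to a positive constant times its mean. The fluctuations are therefore of order $n^{1/8}$. We also prove that the geodesics of two independent families of lengths share on average at least a constant times $n^{1/4}$ edges. The proofs use Kammerer's time reversal of the uniform peeling exploration: we reverse the exploration of one family of lengths in order to locate the geodesic of the other.
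\end{abstract}

\section{Introduction}

\subsection{First passage percolation on random triangulations}

Let $\tn$ be a uniform rooted triangulation of the sphere with $n$ vertices, loops and multiple edges being allowed. Give the edges of its dual independent exponential lengths $\omega=(\omega_e)$ of mean one. The dual becomes a metric graph, whose distance $d$ is the first passage percolation (fpp) distance. Its balls grow as in the Eden model. Let $x$ be the root face and let $y$ be uniform among the other faces. We write
\[
T=d(x,y)
\]
and denote by $\gamma$ the geodesic between $x$ and $y$. The symbols $\qP,\qE,\qV,\qC$ refer to the conditional law given $(\tn,x,y)$, under which only the lengths are random.

The first order behaviour of this model is known. Ambj\o rn and Budd \cite{AB} computed its two-point function. Answering a question of Miller and Sheffield \cite[Question 9.14]{MS16}, Curien and Le Gall \cite{CLG} proved the shape theorem
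\begin{equation}\label{shape}
n^{-1/4}\max_{f,f'}\big|d(f,f')-2\sqrt3\,d_{\rm gr}(f,f')\big|\xrightarrow[n\to\infty]{(\P)}0,
\end{equation}
where $d_{\rm gr}(f,f')$ is the graph distance in $\tn$ between vertices incident to the faces $f$ and $f'$. See \cite{Leh} for related results on other maps. Together with the convergence to the Brownian sphere \cite{LG}, this implies that
\begin{equation}\label{tight}
n^{-1/4}\,T\quad\text{is tight in }(0,\infty).
\end{equation}

After the shape theorem, the central question in fpp is the size and the law of the fluctuations. On $\mathbb Z^2$, the variance of the passage time at distance $r$ is conjectured to be of order $r^{2/3}$, with a non-Gaussian limit. Kesten \cite{Kes} showed that it is $O(r)$. It is in fact $O(r/\log r)$ by \cite{BKS,BR}, and this last bound has been improved for rotationally invariant models \cite{BSS}. On random planar maps, Kesten's argument still gives a linear upper bound. As far as we know, neither the order of the fluctuations nor their law had been determined.

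\subsection{Main results}

We say that an event holds with high probability if its probability tends to $1$ as $n\to\infty$. Let $\Phi$ be the standard Gaussian distribution function.

\paragraph{The passage time.} Our main result is a central limit theorem for a fixed triangulation.

\begin{theorem}\label{thmCLT}
There are constants $\sigma>0$ and $c>0$ such that, with high probability,
\[
\big|\qV(T)-\sigma^2\,\qE T\big|\le n^{1/4-c}
\qquad\text{and}\qquad
\sup_{u\in\mathbb R}\left|\qP\left(\frac{T-\qE T}{\sigma\sqrt{\qE T}}\le u\right)-\Phi(u)\right|\le n^{-c}.
\]
\end{theorem}

The fluctuation exponent is thus $1/2$, and the sublinear variance bound of the square lattice fails. By \eqref{shape}, the ratio $(T-\qE T)/\sqrt{d_{\rm gr}(x,y)}$ converges in law to a centred Gaussian variable of variance $2\sqrt3\,\sigma^2$. Moreover, no function of $(\tn,x,y)$ approximates $T$ within $o(n^{1/8})$. In particular, the maximum in \eqref{shape} is at least of order $n^{1/8}$.

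\paragraph{The geodesic.} The reason for Theorem \ref{thmCLT} is that the triangulation almost determines the geodesic. Let $\omega'$ be an independent copy of $\omega$ on the same triangulation, and define $d'$, $T'$ and $\gamma'$ from $\omega'$.

\begin{theorem}\label{thmGeo}
There is $c>0$ such that, with high probability,
\[
\qE\big[\#\{\text{edges common to $\gamma$ and $\gamma'$}\}\big]\ge c\,\qE T .
\]
Furthermore, for every $\vp>0$ there is $c_\vp>0$ such that, with high probability, the points of $\gamma$ at $d$-distance more than $n^\vp$ from $\gamma'$ have total length at most $n^{-c_\vp}T$.
\end{theorem}

\subsection{Perspectives}

\paragraph{Centering.} Theorem \ref{thmCLT} centres $T$ at its conditional mean. It does not say how close $\qE T$ is to $2\sqrt3\,d_{\rm gr}(x,y)$, and the proof does not give the value of $\sigma$.

\paragraph{Other lengths.} We use the lack of memory of the exponential law in an essential way, although we expect the results to hold for other laws. See Section \ref{secConj}.

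\subsection{Techniques}

Our starting point is the time reversal of the uniform peeling exploration, introduced by Kammerer \cite{Kam} to describe fpp geodesics to the root of Boltzmann maps. Given the perimeter process, the explored region can be rebuilt from its boundary inwards, each piece being glued at an independent uniform position. For triangulations, the corners of the boundary then form a critical branching process, up to a change of measure with polynomial density. Similar branching structures are known for the graph distance \cite{Kri} and for the Brownian sphere \cite{MS21}.

We apply the reversal to $\omega$, and use the result as a coordinate system in which to study $\omega'$. Over a distance $L$, the metrics $d$ and $d'$ differ by about $\sqrt L$, so $\gamma'$ is nearly a $d$-geodesic at every scale. We therefore need to extend Kammerer's description from geodesics to near-geodesics. We do so by delaying the exploration on an arc of the boundary, and by trapping a near-geodesic between two coalescing geodesics. Trapping arguments of this kind are used in the continuum in \cite{MQ}. It follows that if $\gamma'$ is within $L^{0.9}$ of $\gamma$, then it is typically within $L^{0.6}$ of $\gamma$ a distance $L$ further on. Iteration brings the two paths within distance $n^\vp$.

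This has two consequences. First, $T'$ is close to a sum of independent block passage times, as in thin cylinders \cite{CD}. The branching structure gives a law of large numbers for their variances, whence $\qV(T)=\sigma^2\qE T+O(n^{1/4-c})$ for some $\sigma\ge0$. Second, a lower bound in the style of Newman and Piza \cite{NP} gives $\qV(T)\ge n^{1/4-o(1)}$. These two estimates force $\sigma>0$.

\subsection{Plan of the paper}

Section \ref{secRev} presents the exploration and its reversal. Section \ref{secNear} studies near-geodesics, and Section \ref{secPin} applies the results to $\gamma'$. Both theorems are proved in Section \ref{secBlocks}. Section \ref{secConj} contains two conjectures.

Throughout, $n$ is large and we set
\[
r=n^{1/4},\qquad \lambda=\log n .
\]
By \eqref{tight}, $r/\lambda\le T\le r\lambda$ with high probability. An event holds with \emph{overwhelming} probability if its complement has probability $O(n^{-A})$ for every $A$. The constants $c,C>0$ do not depend on $n$ and may change from line to line.

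\section{The uniform exploration and its time reversal}\label{secRev}

\subsection{The uniform peeling exploration}

We explore $\tn$ from $x$ towards $y$ by the edge peeling of \cite{Bud}; see also \cite{Cur}. The explored region at time $t$ is a map with one hole, which contains $y$. The boundary of the hole is a cycle of $P_t$ \emph{sides}, and two consecutive sides are separated by a \emph{corner}. Initially the explored region is $x$ and $P_0=3$. Each side is peeled at rate one, with one of two outcomes.
\begin{itemize}
\item A new triangle is discovered behind the side, and the perimeter increases by $1$. If this triangle is $y$, the exploration stops instead.
\item The side is glued to another side, which splits the hole in two. The hole not containing $y$ is revealed and filled in. If it has perimeter $j\ge0$, then $j+2$ consecutive sides disappear from the boundary.
\end{itemize}
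By the lack of memory of the lengths, this exploration can be realised as the growth of the $d$-ball around $x$. It then stops at time $T$.

We call a time $t\in(0,T)$ a \emph{level}. Each side at level $t$ carries one point of the metric graph at distance $t$ from $x$. We identify the side with this point, and write $\partial_t$ for the cyclically ordered set of these points. Let $H_t$ be the explored part of the metric graph, including $\partial_t$ and the holes that were filled in. A path can enter $H_t$ only through $\partial_t$. For $s<t$, the geodesic from $z\in\partial_t$ to $x$ meets $\partial_s$ at one point, the \emph{ancestor} of $z$. Let $a_t$ be the point of $\gamma$ on $\partial_t$, and put
\[
I_t(b)=\{z\in\partial_t:\ z\text{ is at most }\lceil b^2\rceil\text{ steps from }a_t\text{ along }\partial_t\}.
\]

Let $\mathcal F_t$ be generated by the exploration up to time $t$ and by the lengths in $H_t$. We use the following two forms of the spatial Markov property. They hold for any rule that chooses the next side from what has been revealed and from auxiliary randomness.
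\begin{enumerate}
\item[(M1)] Given $\mathcal F_t$, on $\{t<T\}$, the hole contains a uniform triangulation with a (not necessarily simple) boundary of length $P_t$, the required number of faces, and a marked inner face $y$. The residual lengths of its dual edges are independent exponential variables. This law is invariant under rotation of the boundary, and a rotation does not change $T$. Hence $a_t$ is uniform on $\partial_t$ given $\mathcal F_t$ and $T$.
\item[(M2)] Step by step, the perimeter and the number of unexplored faces form a Markov chain whose transitions do not depend on which side is peeled. Hence the law of the sequence of perimeters is the same for all rules. Conditioning on this sequence does not alter the rule by which the sides and the times are drawn.
\end{enumerate}

\subsection{Reversing the exploration}\label{subRev}

Let $g=(12\sqrt3)^{-1/2}$. The number of rooted triangulations with $n$ vertices is of order $g^{-2n}n^{-5/2}$; see \cite[Section 2.1]{CLG}. Let $W^{(j)}$ be the total weight of rooted triangulations with a boundary of length $j$, each inner face having weight $g$, with $W^{(0)}=1$. The normalised weights define the Boltzmann triangulation of perimeter $j$. With $\kappa=(6+4\sqrt3)^{1/2}$, put
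\[
\nu(1)=g\kappa,\qquad \nu(-k)=2W^{(k-2)}\kappa^{-k}\quad(k\ge2),
\]
and $\nu=0$ elsewhere. This is the step distribution of \cite{Bud} for critical triangulations. The classical formula for the generating function of the $W^{(j)}$ reads
\[
\sum_k\nu(k)s^k=1+\nu(1)\,s^{-1}(s-1)^{3/2}(s+2\sqrt3-3)^{1/2},\qquad s\ge1 .
\]
We only need that $\nu$ is a centred probability measure and that $\nu(-k)\sim Ck^{-5/2}$.

We define two reference laws, which do not depend on $n$. Under $\Q^\to$, the perimeter starts from $3$, jumps from $p$ to $p+k$ at rate $p\,\nu(k)$, and is killed when it becomes non-positive.

Under $\Q^\leftarrow$, we start from a cycle of $q\ge1$ sides, where $q$ has law proportional to $\nu(-q-3)$. One side is marked. The outside of the cycle is filled by a triangle $y$ on the marked side and a Boltzmann triangulation of perimeter $q+1$. The inside is then built as follows. Each corner rings at rate one, and draws an independent integer with law $\nu$.
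\begin{itemize}
\item If the integer is $1$, a triangle is glued on the two sides adjacent to the corner. Its third side replaces them, and the corner dies.
\item If it is $-k$, then $k$ sides are inserted at the corner. The first and the last belong to the same edge, and the other $k-2$ bound an independent Boltzmann triangulation. The corner is replaced by $k+1$ corners.
\end{itemize}
The process stops if no corner is left. The descendants of distinct corners form independent critical branching processes. The \emph{lineage} of a side follows it and, whenever a triangle is glued on it, passes through this triangle to its third side.

The next statement is Proposition 2.1 of \cite{Kam}, adapted to triangulations of fixed size.

\begin{proposition}\label{propRev}
The exploration read backwards, level $t$ corresponding to time $T-t$, is the initial part of a process whose law has density at most $n^C$ with respect to $\Q^\leftarrow$. The lineages are the geodesics to $x$, and the lineage of the marked side is $\gamma$. Likewise, $(P_t)_{t<T}$ is the initial part of a process whose law has density at most $n^C$ with respect to $\Q^\to$.
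\end{proposition}

\begin{proof}
Let the size vary, and give each rooted triangulation with a marked non-root face $y$ the weight $g^{\#\text{faces}-2}$. Let $p_0=3,p_1,\dots,p_N$ be the successive perimeters before $y$ is discovered. A new triangle contributes $g$. A filled hole of perimeter $j$ contributes $2W^{(j)}$, as it may lie on the left or on the right. The hole left after discovering $y$ contributes $W^{(p_N+1)}$. The powers of $\kappa$ telescope, so the weight of the sequence is
\[
\frac{\kappa^6}{2}\,\nu(-p_N-3)\prod_{i<N}\nu(p_{i+1}-p_i).
\]
Given the sequence, the fillings are independent Boltzmann triangulations and the holding times are independent exponential variables of rates $p_0,\dots,p_N$.

On the boundary of length $p_i$, the previous step has left a distinguished corner: the tip of the new triangle, or the corner at which a hole was closed. (For $i=0$ we use the root.) The next step acts on a block of consecutive sides. The position of this block relative to the corner is uniform, independently for each $i$. Equivalently, the position of the corner relative to the block is uniform. Read in this second way, the description is that of the first $N$ steps and $N+1$ holding times under $\Q^\leftarrow$, on the event that three sides are present after step $N$.

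We now restrict to size $n$, which has total weight of order $n^{-3/2}$ and forces $N\le3n$. After time $T$ we continue with the reference dynamics. Summing over $N$ gives both density bounds. Finally, the geodesic from a discovered triangle to $x$ leaves it through the side by which it was discovered. This identifies lineages with geodesics.
\end{proof}

In particular, an event that has overwhelming probability under $\Q^\to$ or $\Q^\leftarrow$ also has overwhelming probability for the exploration.

Let $I$ be a proper arc of $\partial_t$. Its \emph{slice} is the part of the map built, in the reversed exploration, by the corners between the points of $I$ and by their descendants. The lineages of the two endpoints of $I$ are the \emph{walls} of the slice. By construction, a path in $H_t$ that starts from $I$ cannot leave the slice, above any given lower level, without meeting a wall.

\subsection{Preliminary estimates}

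Let $(S_i)$ be a $\nu$-random walk from $0$. Truncating the steps at $u$ and applying Kolmogorov's inequality gives the first of the bounds
\begin{equation}\label{walk}
\P\Big(\max_{i\le N}|S_i|\ge u\Big)\le CNu^{-3/2},\qquad \E\big[|S_1|\,(|S_1|\wedge m)\big]\le C\sqrt m .
\end{equation}
The second follows directly from the tail of $\nu$.

\begin{lemma}\label{lemGW}
Under $\Q^\leftarrow$, let $Z_s$ be the number of descendants of $m$ given corners after time $s$. Then $Z_s\le m/2$ has probability at most $Cs/\sqrt m$, and $Z_s>0$ has probability at most $C\sqrt m/s$.
\end{lemma}

\begin{proof}
Until it leaves $(m/2,2m)$, the process $Z$ makes steps distributed as $-S_1$ at rate at most $2m$. The first bound thus follows from \eqref{walk}. As $\nu$ is centred, the generator of $Z$ applied to the square root equals, at $z\ge1$,
\[
z\sum_k\nu(k)\Big(\sqrt{z-k}-\sqrt z+\frac{k}{2\sqrt z}\Big).
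\]
Each bracket is non-positive, and is at most $-c\sqrt z$ when $k\le-z$. The expression is therefore at most $-c$. So the extinction time has mean at most $C\sqrt m$.
\end{proof}

Under $\Q^\to$ the killing rate at $p$ is at least $cp^{-1/2}$. Hence $\int P_t^{-1/2}dt$ has an exponential tail. By Proposition \ref{propRev}, with overwhelming probability,
\begin{equation}\label{small}
\mathrm{Leb}\{t<T:\ P_t\le p\}\le\lambda^2\sqrt p\qquad\text{for all }p\ge1 .
\end{equation}

A random set $B$ of levels is \emph{sparse} if there is $c>0$ such that, for large $n$,
\[
\E\big[\mathrm{Leb}(B)\,\mathbf 1_{T\le r\lambda}\big]\le r^{1-c}.
\]
Finite unions and translates of sparse sets are sparse. So are the set $\{t:P_t<r^{1.8}\}$, by \eqref{small}, and the set of levels within $r^{0.9}$ of $0$ or $T$. We always discard these two sets when a statement is made outside a sparse set.

\begin{lemma}\label{lemTransfer}
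Let $1\le L\le r^{0.9}$ and $c>0$. Consider one of the two processes of Proposition \ref{propRev}. Let $B_u$ be an event determined by this process up to time $u+L$. Assume that, under the reference law, its conditional probability given the process up to time $u$ is at most $r^{-c}$. Then, for the exploration, $\E\,\mathrm{Leb}\{u\le r\lambda:B_u\text{ occurs}\}\le r^{1-c'}$ for some $c'>0$.
\end{lemma}

\begin{proof}
We may assume that $c\le1/20$. Fix $u\in[0,L)$ and let $K=\lceil r\lambda/L\rceil$. Under the reference law, the number of $j<K$ such that $B_{u+jL}$ occurs is dominated by a binomial variable of mean $Kr^{-c}\ge r^{1/20}$. It is thus at most $2Kr^{-c}$ with overwhelming probability, uniformly in $u$. The same holds for the exploration, and we integrate over $u$.
\end{proof}

\section{Coalescence of near-geodesics}\label{secNear}

This section involves only $\omega$. The \emph{excess} of a point $z$ of the metric graph is
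\[
\ex(z)=d(x,z)+d(z,y)-T\ge0 .
\]
It does not increase along a geodesic towards $x$. For $z\in\partial_t$ it is at most $d(z,a_t)$.

\subsection{Coalescence of an arc}

\begin{lemma}\label{lemCoal}
Let $0<\beta<\beta'<4/5$. Outside a sparse set of levels $t$, the corners inside $I_t(r^\beta)$ have no descendant at level $t-r^{\beta'}$. In particular, the points of $I_t(r^\beta)$ have the same ancestor at that level, and $I_t(r^\beta)$ has $d$-diameter at most $2r^{\beta'}$.
\end{lemma}

\begin{proof}
The arc is centred on the marked lineage, so it is known at time $T-t$ of the reversed exploration. Apply Lemmas \ref{lemGW} and \ref{lemTransfer}.
\end{proof}

\subsection{Points of small excess}

For $z\in\partial_t$, let $G_t(z)$ be the length of the shortest path from $y$ to $z$ that avoids $H_t$ before its end, minus $T-t$. This quantity is non-negative, possibly infinite, and vanishes at $a_t$.

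\begin{lemma}\label{lemTie}
Let $0<\alpha<\beta<4/5$, $s=r^\alpha$ and $m=\lfloor r^{2\beta}/2\rfloor$. Outside a sparse set of levels $t$, every $z\in\partial_t$ with $G_t(z)\le s$ is at most $m$ steps from $a_t$.
\end{lemma}

\begin{proof}
Let $\delta=r^{-\min((\beta-\alpha)/2,\,1/30)}$. Write $p=P_t$ and $N=\lceil4ps\rceil$. We say that $t$ is \emph{regular} if $p\ge r^{1.8}$, if at least $N$ further steps are made before $y$ is discovered, and if the increments $\xi_1,\dots,\xi_N$ of the perimeter at these steps satisfy
\begin{equation}\label{regular}
\max_{j\le N}|\xi_1+\dots+\xi_j|\le\delta p,\qquad \sum_{j\le N}|\xi_j|\,(|\xi_j|\wedge m)\le\delta mp .
\end{equation}
By \eqref{walk}, the conditional probability under $\Q^\to$ that \eqref{regular} fails is at most
\[
C\delta^{-3/2}\frac{s}{\sqrt p}+C\frac{s}{\delta\sqrt m}\le r^{-c}.
\]
As long as the first condition holds, steps occur at rate at least $p/2$. So, except with probability $e^{-cps}$, a violation or the $N$-th step occurs before time $t+16s$. Lemma \ref{lemTransfer} with $L=16s$ and \eqref{small} now give
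\begin{equation}\label{irregular}
\int_0^{r\lambda}\P(t<T,\ t\text{ is not regular})\,dt\le r^{1-c}.
\end{equation}

Fix $t$ and condition on $\mathcal F_t$, on the event $\{t<T,\ p\ge r^{1.8}\}$. Let $J$ be an independent uniform arc of $m$ sides of $\partial_t$. With the same residual lengths, consider the \emph{delayed} exploration, in which growth starts at once from the sides outside $J$, and after time $s$ from the sides of $J$. Let $D$ be the event that $y$ is reached from $J$, that is,
\[
D=\Big\{s+\min_JG_t<\min_{\partial_t\setminus J}G_t\Big\}.
\]
On $D$, the arc $J$ contains $a_t$ and every $z$ with $G_t(z)\le s$. Let $E$ be the event in the statement of the lemma. Since $J$ is independent and contains $a_t$ with probability $m/p$,
\begin{equation}\label{upperD}
\P(D\mid\mathcal F_t)\le\frac mp\,\P(E\mid\mathcal F_t).
\end{equation}

At the end of the delay, let $p^*$ be the perimeter and let $m^*$ be the number of sides of $J$ still on the boundary. Put $m^*/p^*=0$ if $y$ has already been discovered. From then on all sides grow. By (M1), the one from which $y$ is reached is uniform, so
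\[
\P(D\mid\mathcal F_t)\ge\E[m^*/p^*\mid\mathcal F_t].
\]
By (M2), the increments of the delayed exploration have the same law as those of the original one. Condition on these increments, and assume that they satisfy the conditions of regularity. The total rate is at most $2p$ during the first $N$ steps. So fewer than $N$ steps occur during the delay, except with probability at most $\delta$.

During the delay, the remaining sides of $J$ form an arc, and the peeled side is uniform among at least $p/2$ other sides. A step with increment $-k$ reaches this arc with probability at most $4k/p$, and removes at most $k\wedge m$ of its sides. By \eqref{regular}, the expected number of sides of $J$ removed by those of the first $N$ steps that occur during the delay is at most $4\delta m$. The perimeter stays below $(1+\delta)p$ during these steps. Therefore
\[
\P(D\mid\mathcal F_t)\ge(1-C\delta)\,\frac mp\,\P(t\text{ is regular}\mid\mathcal F_t).
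\]
Comparing with \eqref{upperD}, we get $\P(t<T,\ E^c)\le C\delta+\P(t<T,\ t\text{ is not regular})$. We conclude by \eqref{irregular}.
\end{proof}

We next allow paths that visit $H_t$ on their way.

\begin{lemma}\label{lemTube}
Let $0<\alpha<\beta<4/5$. Outside a sparse set of levels $t$, every $z\in\partial_t$ with $\ex(z)\le r^\alpha$ belongs to $I_t(r^\beta)$.
\end{lemma}

\begin{proof}
Keep the notation $s$ and $m$. Consider the $\lceil r^{2\beta}\rceil$ corners on the left of $a_t$, and those on its right. By Lemmas \ref{lemGW} and \ref{lemTransfer}, outside a sparse set, each of these two groups has more than $m$ descendants at level $t-s$. The ancestor $w\in\partial_{t-s}$ of a point $z\notin I_t(r^\beta)$ is then more than $m$ steps from $a_{t-s}$ in both directions.

Suppose that $\ex(z)\le s$. A geodesic from $y$ to $z$ avoids $H_{t-s}$, since otherwise $\ex(z)\ge2s$. Following it by the lineage from $z$ to $w$ shows that $G_{t-s}(w)\le s$. By Lemma \ref{lemTie}, this happens only on a sparse set of levels.
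\end{proof}

\subsection{Near-geodesics approach the geodesic}

The point of the next proposition is that the final distance to $\gamma$ is much smaller than the excess allowed at the start.

\begin{proposition}\label{propFunnel}
Let $L=r^\theta$ with $0<\theta\le0.6$. Outside a sparse set of levels $t$, for all $z\in\partial_{t+L}$ and $w\in\partial_t$,
\[
\ex(z)\le L^{0.9}\quad\text{and}\quad d(z,w)\le L+L^{0.55}\qquad\Longrightarrow\qquad d(w,a_t)\le L^{0.6}.
\]
\end{proposition}

\begin{proof}
Call $v\in\partial_{t+L}$ \emph{unstable} if a path in $H_{t+L}$ of length at most $L+L^{0.55}$ joins $v$ to a point of $\partial_t$ that is more than $\lceil L^{1.14}\rceil$ steps from the ancestor of $v$. If $a_{t+L}$ is unstable, the end of this path has excess at most $L^{0.55}$ and lies outside $I_t(L^{0.57})$. By Lemma \ref{lemTube}, the set of such $t$ is sparse.

Let $v^-$ and $v^+$ be the endpoints of $I=I_{t+L}(L^{0.95})$. The set of unstable points is $\mathcal F_{t+L}$-measurable. By (M1), each of $a_{t+L}$, $v^-$ and $v^+$ is uniform on $\partial_{t+L}$ given $\mathcal F_{t+L}$ and $T$. So the set of $t$ for which $v^-$ or $v^+$ is unstable is also sparse. By Lemmas \ref{lemCoal} and \ref{lemTube}, we may further assume that:
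\begin{itemize}
\item the points of $\partial_{t+L}$ of excess at most $L^{0.92}$ lie in $I$;
\item the corners inside $I$ have no descendant at level $t+L-L^{0.97}$;
\item the arc $I_t(L^{0.57})$ has $d$-diameter at most $2L^{0.59}$.
\end{itemize}

Take $z$ and $w$ as in the statement. Let $\pi$ be a geodesic from $z$ to $w$, and let $z'$ be its last point on $\partial_{t+L}$. After $z'$, the path $\pi$ stays in $H_{t+L}$. Since $d(z',w)\ge L$, we have $d(z,z')\le L^{0.55}$. Hence $\ex(z')\le L^{0.92}$ and $z'\in I$.

The slice of $I$ closes above level $t$. So after $z'$ the path $\pi$ meets a wall, say the lineage of $v^+$, at a point $u$. We have
\[
d(v^+,u)=t+L-d(x,u)\le d(z',u).
\]
Following the wall from $v^+$ to $u$, and then $\pi$, we obtain a path in $H_{t+L}$ from $v^+$ to $w$ of length at most $L+L^{0.55}$. The ancestor of $v^+$ is $a_t$, and $v^+$ is not unstable. Thus $w\in I_t(L^{0.57})$, and $d(w,a_t)\le 2L^{0.59}\le L^{0.6}$.
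\end{proof}

\section{The geodesic of an independent family of lengths}\label{secPin}

\subsection{Concentration}

For exponential lengths, a bound of Kesten's type holds on any graph, by the standard representation in terms of Gaussian variables.

\begin{lemma}\label{lemConc}
Let $X$ be the minimum of $\sum_{e\in\pi}\omega_e$ over a fixed finite family of edge sets $\pi$, possibly truncated from above by a constant. Then $\P(|\sqrt X-\E\sqrt X|\ge u)\le2e^{-u^2}$ for $u\ge0$. Consequently, $\E|X-\E X|^k\le C_k(1+\E X)^{k/2}$ for every $k\ge1$.
\end{lemma}

\begin{proof}
Write $\omega_e=|\zeta_e|^2/2$, where the $\zeta_e$ are independent standard Gaussian vectors in $\mathbb R^2$. Then $\sqrt X$ is a minimum of $2^{-1/2}$-Lipschitz functions of $\zeta$, and the Gaussian concentration inequality applies. The moment bound follows by squaring.
\end{proof}

In particular, with high probability,
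\begin{equation}\label{mean}
|T-\qE T|\le r^{0.51}\qquad\text{and}\qquad r/(2\lambda)\le\qE T\le2r\lambda .
\end{equation}

We identify the metric graphs of $\omega$ and $\omega'$ linearly on each edge. Let $\Omega$ be the event that all the lengths $\omega_e,\omega'_e$ are at most $\lambda^2$ and that, for all points $z,w$,
\begin{equation}\label{compare}
|d(z,w)-d'(z,w)|\le\lambda^3\sqrt{1+d(z,w)\wedge d'(z,w)} .
\end{equation}
By Lemma \ref{lemConc} and a union bound over pairs of faces, $\Omega$ has overwhelming probability.

Orient $\gamma'$ from $y$ to $x$, and put $\Delta=r^{0.51}$. On $\Omega\cap\{T\le r\lambda\}$, the distances $d$ and $d'$ between two points of $\gamma'$ differ by at most $\Delta/3$. If $z$ precedes $w$ on $\gamma'$, then $T'=d'(y,z)+d'(z,w)+d'(w,x)$ and $d(y,z)\ge T-d(x,z)$. Hence
\begin{equation}\label{global}
\ex(z)\le\Delta\qquad\text{and}\qquad d'(z,w)\le d(x,z)-d(x,w)+\Delta .
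\end{equation}

\subsection{The two geodesics stay close}

Let $z_t\in\partial_t$ be the first point of $\gamma'$ in $H_t$. The points $z_t$ are visited in decreasing order of $t$.

\begin{lemma}\label{lemSpeed}
Let $L=r^\theta$ with $0<\theta\le0.6$. Outside a sparse set of levels $t$, we have $d'(z_{t+L},z_t)\le L+L^{0.52}$.
\end{lemma}

\begin{proof}
Work on $\Omega\cap\{T\le r\lambda\}$ and fix $u\in(0,L)$. Consider the differences $d'(z_{t+L},z_t)-L$ for $t=u,u+L,\dots$ with $t+L<T$. There are at most $r\lambda/L$ of them. Each is at least $-2\lambda^3\sqrt L$ by \eqref{compare}, because $d(z_{t+L},z_t)\ge L$. Their sum is at most $\Delta$ by \eqref{global}. The sum of their positive parts is thus at most $3\lambda^4r/\sqrt L$. Integrating over $u$, the exceptional levels have measure at most $3\lambda^4rL^{-0.02}$.
\end{proof}

\begin{proposition}\label{propPin}
For every $\alpha>0$, we have $d(z_t,a_t)\le r^\alpha$ outside a sparse set of levels. Moreover, $\gamma'\cap\partial_t\subset I_t(r^{0.38})$ outside a sparse set of levels.
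\end{proposition}

\begin{proof}
We again work on $\Omega\cap\{T\le r\lambda\}$. Let $\alpha_j=0.54\,(2/3)^j$. By \eqref{global}, $\ex(z_t)\le r^{\alpha_0}$ for all $t$. Assume that $\ex(z_t)\le r^{\alpha_j}$ outside a sparse set, and define $L$ by $L^{0.9}=r^{\alpha_j}$. By Lemma \ref{lemSpeed} and \eqref{compare}, outside a sparse set, the points $z_{t+L}$ and $z_t$ satisfy the hypotheses of Proposition \ref{propFunnel}. Hence, outside a sparse set,
\[
\ex(z_t)\le d(z_t,a_t)\le L^{0.6}=r^{\alpha_{j+1}} .
\]
Finitely many iterations give the first claim.

For the second claim take $L=r^{0.6}$, and let $z\in\gamma'\cap\partial_t$. Since $L>\Delta$, \eqref{global} shows that $z$ precedes $z_{t-L}$. Outside a sparse set, Lemma \ref{lemSpeed} and \eqref{compare} then give
\[
d'(z_t,z)=d'(z_t,z_{t-L})-d'(z,z_{t-L})\le L^{0.52}+2\lambda^3\sqrt L\le r^{0.32}.
\]
With the first claim for $\alpha=0.36$, we get $\ex(z)\le r^{0.37}$. Now apply Lemma \ref{lemTube}.
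\end{proof}

\subsection{Application: a first lower bound}

Let $p_e=\qP(e\in\gamma)$. Almost everywhere, $\partial T/\partial\omega_e=\mathbf 1_{e\in\gamma}$. Integration by parts against the exponential law gives $\qC(T,\omega_e)=\qE[\omega_e\mathbf 1_{e\in\gamma}]$. Since $\qP(\omega_e\le u)\le u$, and since $\mathbf 1_{e\in\gamma}$ is non-increasing in $\omega_e$,
\begin{equation}\label{cov}
p_e^2/2\le\qC(T,\omega_e)\le p_e .
\end{equation}

\begin{proposition}\label{propLower}
For every $\vp>0$, with high probability, $\sum_e\qC(T,\omega_e)^2\ge r^{1-\vp}$.
\end{proposition}

\begin{proof}
Fix a small $\alpha>0$. By Proposition \ref{propPin} and Lemma \ref{lemTube}, $z_t\in I_t(r^{2\alpha})$ outside a sparse set. By Markov's inequality, with high probability, the levels $t$ such that
\[
\P\big(z_t\in I_t(r^{2\alpha})\mid\tn,x,y,\omega\big)\ge1/2
\]
have measure at least $T/2$. The arc has at most $3r^{4\alpha}$ points, and under this conditioning $\gamma'$ uses the edge $e$ with probability $p_e$. At each such level, $\partial_t$ therefore meets an edge with $p_e\ge r^{-4\alpha}/6$. On $\Omega$, a given edge meets $\partial_t$ for a set of levels of measure at most $\lambda^2$. So there are at least $T/(2\lambda^2)$ such edges. By \eqref{cov}, the sum is at least $r^{1-17\alpha}$.
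\end{proof}

\section{Gaussian fluctuations}\label{secBlocks}

\subsection{Cutting the passage time into blocks}

Call a level $t$ \emph{good} if:
\begin{enumerate}
\item[(G1)] $\gamma'\cap\partial_t\subset I_t(r^{0.38})$;
\item[(G2)] $I_t(r^{0.4})$ has $d$-diameter at most $2r^{0.41}$;
\item[(G3)] every point of $\partial_t$ of excess at most $\Delta$ lies in $I_t(r^{0.52})$.
\end{enumerate}
By Proposition \ref{propPin} and Lemmas \ref{lemCoal} and \ref{lemTube}, the other levels form a sparse set, say with exponent $c_0$. Fix $\eta=\min(c_0/4,1/50)$. Let $R=R_n$ be any deterministic sequence such that
\begin{equation}\label{range}
r^{1-2\eta}\le R\le r^{1-\eta},
\end{equation}
and put $m=\lceil R^{2+\eta}\rceil$. Let $U$ be an independent uniform variable on $[0,R]$, and let $\mathcal G=\sigma(\tn,x,y,\omega,U)$.

Let $t_0<\dots<t_k$ be the levels of the form $U+iR$. Put $J_i=I_{t_i}(R^{0.4})$, so that $I_{t_i}(r^{0.38})\subset J_i\subset I_{t_i}(r^{0.4})$. Put also $J_{-1}=\{x\}$ and $J_{k+1}=\{y\}$. The sets $\partial_{t_i}$ cut the metric graph into disjoint \emph{blocks}:
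\begin{itemize}
\item block $-1$ is $H_{t_0}\setminus\partial_{t_0}$;
\item for $0\le i<k$, block $i$ is $H_{t_{i+1}}\setminus(H_{t_i}\cup\partial_{t_{i+1}})$;
\item block $k$ is the complement of $H_{t_k}$.
\end{itemize}
For $0\le i<k$, we say that block $i$ is \emph{wide} if $P_{t_{i+1}}\ge2m+1$ and if each of the two groups of $m$ corners on either side of $a_{t_{i+1}}$ has more than $m/2$ descendants at level $t_i$. These $2m$ corners generate the \emph{central slice} of the block.

A \emph{crossing} of block $i$ is a simple path from $J_{i+1}$ to $J_i$ which, apart from its endpoints, lies in the block. If the block is wide, we also require the path to avoid the walls of the central slice. The \emph{cost} of a crossing is the sum of $\omega'_e$ over the edges that it contains entirely. Let $X_i$ be the minimum of $2R$ and of the costs of all crossings of block $i$, and let $Y=\sum_{i=-1}^kX_i$.

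Given $\mathcal G$, the $X_i$ depend on disjoint sets of lengths, and are therefore independent. By Lemma \ref{lemConc},
\begin{equation}\label{moments}
\E\big[\,|X_i-\E[X_i\mid\mathcal G]|^{\ell}\mid\mathcal G\big]\le CR^{\ell/2},\qquad\ell=2,3,4 .
\end{equation}

\begin{lemma}\label{lemSum}
With high probability, $\mathrm{Var}(T'-Y\mid\mathcal G)\le r^{1-\eta/3}$.
\end{lemma}

\begin{proof}
Assume that $r/\lambda\le T\le r\lambda$, that $\Omega$ holds, and that all the $t_i$ are good. We claim that
\begin{equation}\label{sandwich}
0\le T'-Y\le r^{0.46}.
\end{equation}
Consider the part of $\gamma'$ between its last visit to $\partial_{t_{i+1}}$ before $z_{t_i}$ and the point $z_{t_i}$. For the two end blocks, start from $y$ or end at $x$. By (G1), this part goes from $J_{i+1}$ to $J_i$ within block $i$.

Suppose that the block is wide and that this part meets a wall. The meeting point has excess at most $\Delta$, and so does the point $w$ of this wall at level $t_i$. By (G3), $w\in I_{t_i}(r^{0.52})$. But $w$ is more than $m/2\ge r^{1.9}$ steps from $a_{t_i}$ in both directions, a contradiction. So $\gamma'$ contains a crossing of every block, and $Y\le T'$.

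By \eqref{global}, these crossings cost at most $R+\Delta<2R$. Hence each $X_i$ is the cost of a crossing. We join these optimal crossings to one another. By (G2) and \eqref{compare}, each junction costs at most $4r^{0.41}$, including the two incomplete edges. There are at most $2\lambda r^{2\eta}$ junctions, which proves \eqref{sandwich}.

Averaging over $U$, the probability that $T\le r\lambda$ and that some $t_i$ is not good is at most $r^{1-c_0}/R\le r^{-2\eta}$. So, with high probability, \eqref{sandwich} fails with conditional probability at most $r^{-\eta}$ given $\mathcal G$.

Let $D=T'-Y$, and let $\widetilde D$ be a conditionally independent copy of $D$. Lemma \ref{lemConc}, \eqref{mean} and \eqref{moments} give $\E[(D-\widetilde D)^4\mid\mathcal G]\le C(r\lambda)^2$ with high probability. By the Cauchy--Schwarz inequality,
\[
2\,\mathrm{Var}(D\mid\mathcal G)=\E[(D-\widetilde D)^2\mid\mathcal G]\le r^{0.92}+C\lambda r^{1-\eta/2}.\qedhere
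\]
\end{proof}

\subsection{A law of large numbers for the variances}

For a square integrable variable $F$, put
\[
\V_0(F)=\mathrm{Var}(F\mid\mathcal G),\qquad \V_1(F)=\sum_e\mathrm{Cov}(F,\omega'_e\mid\mathcal G)^2 .
\]
Both are squares of seminorms, and both are additive over functions of disjoint sets of lengths. The variables $\omega'_e-1$ are orthonormal, so $\V_1\le\V_0$. The law of $T'$ given $\mathcal G$ is that of $T$ under $\qP$, and
\[
\V_0(T')=\qV(T),\qquad\V_1(T')=\sum_e\qC(T,\omega_e)^2 .
\]

In a wide block, all crossings stay in the central slice. So $\V_j(X_i)$ is a function of the evolution of its $2m$ corners during time $R$, including the fillings. Extend this function by $0$ when one of the two groups has at most $m/2$ descendants. Let $v_j(R)$ be its expectation when the $2m$ corners evolve as under $\Q^\leftarrow$. The number $v_j(R)$ depends only on $j$ and $R$, and not on $n$. By \eqref{moments}, it lies in $[0,CR]$.

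\begin{lemma}\label{lemLLN}
For $j\in\{0,1\}$, with high probability, $|\V_j(Y)-T\,v_j(R)/R|\le r^{1-\eta/4}$.
\end{lemma}

\begin{proof}
In the reversed exploration, the blocks $k-1,k-2,\dots,0$ start at the times $U',U'+R,\dots$, where $U'$ is $T-U$ modulo $R$. This variable is uniform and independent of the exploration.

Work under $\Q^\leftarrow$, given $U'$. If at least $2m+1$ sides are present at time $U'+iR$, let $A_i$ be the above function of the $2m$ corners around the marked lineage at that time. Otherwise let $A_i=v_j(R)$. By the branching property, the $A_i-v_j(R)$ are martingale differences bounded by $CR$. By the maximal form of Azuma's inequality, with overwhelming probability, all their partial sums up to index $r\lambda/R$ are at most $\lambda^2\sqrt{rR}$ in absolute value.

By Lemma \ref{lemGW}, a block that starts with at least $2m+1$ sides fails to be wide with conditional probability at most $CR^{-\eta/2}$. The same inequality then bounds the number of such blocks by $C\lambda rR^{-1-\eta/2}+\lambda^2\sqrt{r/R}$, with overwhelming probability. Both bounds transfer to the exploration by Proposition \ref{propRev}.

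Finally, $\sqrt m\le2r^{1-\eta/2}$. By \eqref{small} and averaging over $U$, with high probability at most $\lambda^3r^{1-\eta/2}/R$ blocks start with fewer than $2m+1$ sides. Each block that is not wide, including the two end blocks, causes an error of at most $CR$. Since $\V_j(Y)=\sum_i\V_j(X_i)$ and $|k-T/R|\le2$, the lemma follows.
\end{proof}

\begin{proposition}\label{propVar}
There are constants $\sigma_0\ge\sigma_1>0$ such that, for $j\in\{0,1\}$, with high probability,
\[
|\V_j(T')-\sigma_j^2\,\qE T|\le r^{1-\eta/10}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lemSum}, with high probability $|\V_j(T')^{1/2}-\V_j(Y)^{1/2}|\le r^{1/2-\eta/6}$. With Lemma \ref{lemLLN} and \eqref{mean}, this gives, with high probability,
\begin{equation}\label{almost}
\Big|\V_j(T')-\frac{v_j(R)}{R}\,\qE T\Big|\le r^{1-\eta/8}.
\end{equation}
This holds for every sequence $R$ satisfying \eqref{range}, while $\V_j(T')$ and $\qE T$ do not depend on $R$. Apply it to two such sequences. Since they are arbitrary, we get, for large $n$ and all $R,R'$ in the range \eqref{range},
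\[
\Big|\frac{v_j(R)}R-\frac{v_j(R')}{R'}\Big|\le4\lambda r^{-\eta/8}.
\]
The ranges for $n$ and $2n$ overlap, and the right-hand side is summable along $n,2n,4n,\dots$ So $v_j(R)/R$ converges to a limit $\sigma_j^2\ge0$ as $R\to\infty$. Moreover, $|v_j(R)/R-\sigma_j^2|\le r^{-\eta/9}$ in the range \eqref{range}. Inserting this in \eqref{almost} gives the stated estimate.

We have $\sigma_0\ge\sigma_1$ because $\V_0\ge\V_1$. If $\sigma_1$ were zero, then $\V_1(T')\le r^{1-\eta/10}$ with high probability. This contradicts Proposition \ref{propLower} with $\vp=\eta/20$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thmCLT}]
Take $\sigma=\sigma_0$. The estimate on the variance is Proposition \ref{propVar}. With high probability, $\V_0(Y)\ge cr/\lambda$ and there are at most $Cr\lambda/R$ blocks. By \eqref{moments} and the Berry--Esseen inequality for independent summands,
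\[
\sup_u\left|\P\left(\frac{Y-\E[Y\mid\mathcal G]}{\sqrt{\V_0(Y)}}\le u\ \Big|\ \mathcal G\right)-\Phi(u)\right|
\le C\,\frac{(r\lambda/R)\,R^{3/2}}{(r/\lambda)^{3/2}}\le C\lambda^{5/2}r^{-\eta/2}.
\]
By Lemma \ref{lemSum} and Chebyshev's inequality, the centred variables $T'-\qE T$ and $Y-\E[Y\mid\mathcal G]$ differ by more than $r^{1/2-\eta/12}$ with conditional probability at most $r^{-\eta/6}$. Also, $\V_0(Y)/(\sigma^2\qE T)=1+O(\lambda r^{-\eta/10})$. The conditional distribution function of $(T'-\qE T)/(\sigma\sqrt{\qE T})$ is thus uniformly within $n^{-c}$ of $\Phi$. It is the distribution function that appears in the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmGeo}]
The conditional mean number of common edges is $\sum_ep_e^2$. By \eqref{cov} it is at least $\V_1(T')$. By Proposition \ref{propVar} and \eqref{mean}, this exceeds $\sigma_1^2\,\qE T/2$ with high probability. The second claim follows from Proposition \ref{propPin} and Markov's inequality, since $t\mapsto a_t$ parametrises $\gamma$ by length and $T\ge r/\lambda$ with high probability.
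\end{proof}

\section{Conjectures}\label{secConj}

The proof of Proposition \ref{propPin} uses the second metric only through \eqref{compare}. An estimate of this form for the graph distance would therefore keep its geodesics close to $\gamma$ as well. This suggests the following refinement of \eqref{shape}.

\begin{conjecture}
The ratio $\big(T-2\sqrt3\,d_{\rm gr}(x,y)\big)/\sqrt{d_{\rm gr}(x,y)}$ converges in law to a centred Gaussian variable.
\end{conjecture}

We also expect the exponential law to play no role in the conclusions.

\begin{conjecture}
Theorems \ref{thmCLT} and \ref{thmGeo} hold, with other constants, for independent lengths having any common continuous law on $(0,\infty)$ with an exponential moment.
\end{conjecture}

\end{document}
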